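# Optimal Inapproximability of Bounded Synthesis, Maximum Realizability, and Minimum Consistent Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounded synthesis and bounded maximum realizability use SAT and MaxSAT solvers to search for an implementation with at most $k$ states. We ask whether this search can be avoided by accepting a larger implementation that meets fewer requirements. We show that it cannot, even when the specification is a list of demonstrations of total length $n$, which is trivially realizable with $n$ states. First, if a machine with *four* states matches all demonstrations, it is NP-hard under randomized reductions to find one with $n^{1-\varepsilon}$ states that matches a fraction above $1/2+\varepsilon$. Second, let the alphabet be binary and let a machine with $k$ states match all demonstrations. Under the randomized Exponential Time Hypothesis, no algorithm finds, in time $2^{o(k\log k)}\mathrm{poly}(n)$, a machine or even a sequential circuit of size $2^{o(k\log k)}$ that matches a fraction above $1/2+\varepsilon$. Trivial algorithms show that both results are tight. Both apply to the classical minimum consistent DFA problem, where the gaps known from worst-case assumptions were polynomial, or slightly superpolynomial, in the optimum.

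**Keywords:** Bounded synthesis · Maximum realizability · Hardness of approximation · Automata learning

## 1 Introduction

A designer who writes a specification wants a controller that is both correct and small. Solving the synthesis game provides correctness, but the resulting controller may be as large as the game. Bounded synthesis [11] instead fixes a number $k$ of states and passes the search for a controller to a constraint solver. Dimitrova, Ghasemi and Topcu [7] extended this method to conflicting requirements. Their procedure uses MaxSAT to find, among the implementations with $k$ states, one that best satisfies a set of soft specifications. They also proposed adding demonstrations of the desired behavior, which the controller should imitate as far as possible.

The cost of this approach is a search among $2^{\Theta(k\log k)}$ machines, and in the experiments of [7] the solver times out at bounds between six and ten. It is natural to hope for a compromise. When a small implementation satisfies everything, an efficient algorithm might find a somewhat larger one that satisfies most of the requirements.

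In this paper, we show that no such compromise exists in the worst case. We use specifications that are lists of demonstrations, each prescribing one output bit after one input word. For these, two solutions are immediate. One state suffices to match half of the list, and $n$ states suffice to match all of it, where $n$ is the total length. Theorem 1 states that it is NP-hard to do noticeably better, even when four states suffice to match the whole list.

That theorem needs a growing alphabet, since otherwise the four-state machines can be enumerated. For a fixed alphabet, combining enumeration with game solving yields, in polynomial time, an implementation with $2^{O(k\log k)}$ states whenever one with $k$ states exists. Theorem 2 states that this guarantee is optimal up to the constant in the exponent. It remains optimal if the result may be a circuit.

Our reduction turns a constraint system into a distribution on labeled words. A word lists random polynomials $u_1,v_1,\dots,u_L,v_L$ over $\mathbb F_2$, followed by a polynomial $p$. We choose $p$ so that $p+\sum_j u_jv_j$ equals the label at every solution of the system. A machine with a solution built into its transitions needs two bits of memory to compute the label. If there is no solution, a machine can predict the label only by following a linear functional that imitates a solution. Every such functional has high rank, so following it requires computing long inner products, which a small machine cannot do.

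Section 2 discusses related work, and Section 3 provides background. Section 4 formulates the approximation problem and gives the trivial upper bounds. Section 5 contains the reduction, the two theorems, and their consequences for synthesis and learning. Section 6 concludes.

## 2 Related Work

Finkbeiner and Klein [10] advocate synthesis algorithms whose cost is measured against the smallest implementation. Ehlers [9] showed that the size of the smallest strategy in a game is NP-hard to approximate within any polynomial. Balachander et al. [2] study synthesis guided by examples. Recent work on maximizing the set of satisfied objectives [4, 23] places no bound on the implementation size. In our instances the unbounded problem is trivial, so all of the difficulty comes from the size bound.

The closest results concern the smallest deterministic finite automaton (DFA) consistent with a labeled sample. This problem is NP-hard [1, 13], as is the reduction of incompletely specified machines [21]. Pitt and Warmuth [22] proved that, unless $\mathrm P=\mathrm{NP}$, no efficient algorithm finds a consistent automaton with $k^c$ states, where $k$ is the optimum and $c$ is any constant. For growing alphabets they reached $k^{(1-\varepsilon)\log\log k}$. Chalermsook et al. [5] obtained the ratio $n^{1-\varepsilon}$ under $\mathrm{NP}\ne\mathrm{RP}$. There the optimum is a small power of $n$, so the gap is again polynomial in $k$. In contrast, our optimum is a constant in Theorem 1, our gap is exponential and tight in Theorem 2, and both theorems exclude even weak agreement with the sample. Kearns and Valiant [19] proved hardness for arbitrary efficiently evaluable hypotheses, but under cryptographic assumptions. We use only worst-case assumptions.

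Several ingredients of our proof have precedents. Encoding a bit so that any solution of an NP instance decodes it is the idea of witness encryption [12]. Related ideas give hardness results for minimum program and circuit size [16, 17]. Inner products have been used against memory-bounded adversaries in cryptography [14], and our estimate for them is a form of Lindsey's lemma (see [6]). Low-rank solutions of linearized systems were studied by Khot and Saket [20], and rank gaps for moment matrices by Guruswami et al. [15]. We claim no novelty for the existence of such gaps, and we prove the two that we need. The passage from a distribution to a finite sample is the Occam argument of [3].

## 3 Background

We first recall implementations and specifications, then maximum realizability, and finally the facts about constraint satisfaction that we use. Logarithms are to base 2.

### 3.1 Implementations and Specifications

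A *transition system* over a finite input alphabet $\Sigma$ is a tuple $\mathcal T=(S,s_0,\tau)$ with $\tau:S\times\Sigma\to S\times\{0,1\}$. The second component of $\tau$ is the value of a single output proposition $o$. The size of $\mathcal T$ is $|S|$. For a nonempty word $w$, let $\mathcal T(w)$ be the output produced on the last letter of $w$. A DFA is the special case in which the output depends only on the successor state.

A *safety automaton* is a deterministic automaton over $\Sigma\times\{0,1\}$ with a rejecting sink. A transition system satisfies it if none of its traces reaches the sink. Solving the associated safety game decides realizability in polynomial time. In the positive case it gives an implementation with at most as many states as the automaton.

Implementations can also be described succinctly. Consider a formalism for describing functions $\{0,1\}^+\to\{0,1\}$, together with a size measure. We call it a *one-pass representation* if there is a constant $a\ge1$ such that, for every $Z\ge2$:

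- the objects of size at most $Z$ describe at most $2^{Z^a}$ functions, and
- each of these functions is computed by a transition system with at most $2^{Z^a}$ states.

Examples are transition systems, nondeterministic automata, regular expressions, two-way automata, and sequential circuits measured by their number of gates and latches.

### 3.2 Bounded Maximum Realizability

For specifications in linear temporal logic (LTL), $\Sigma$ is the set of valuations of the input propositions. We write $\mathsf X$, $\mathsf F$ and $\mathsf G$ for next, eventually and always. Following [7], soft specifications have the form $\mathsf G\varphi_1,\dots,\mathsf G\varphi_K$, where each $\varphi_i$ is a safety formula. The *value* of $\mathcal T$ is the triple that counts the indices $i$ for which $\mathcal T$ satisfies $\mathsf{GF}\varphi_i$, $\mathsf{FG}\varphi_i$, and $\mathsf G\varphi_i$, respectively. Bounded maximum realizability asks for a system of lexicographically largest value among those that have at most $k$ states and satisfy a hard specification. Our hard specification will be $\mathit{true}$.

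### 3.3 Constraint Satisfaction

A *constraint system* of arity $q$ has variables $y_1,\dots,y_N$ over a finite domain $\Gamma$, where $0\in\Gamma$ and $|\Gamma|\ge2$. Each constraint consists of a set of at most $q$ variables and a list of forbidden assignments to that set. A *solution* is an assignment that violates no constraint. A 3-CNF formula is a system of arity 3 over $\{0,1\}$.

Theorem 1 uses the following form of the low-error PCP theorem. Theorem 2 does not use it.

**Fact 1** (Dinur, Fischer, Kindler, Raz and Safra [8]). *There are a constant $q$ and a polynomial-time algorithm that maps each 3-CNF formula of sufficiently large length $m$ to a constraint system of arity $q$, over a domain of size polynomial in $m$, with the following properties. If the formula is satisfiable, the system has a solution. Otherwise, no assignment satisfies more than a fraction $2^{-(\log m)^{1/3}}$ of the constraints.*

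The *randomized Exponential Time Hypothesis* (rETH; cf. [18]) asserts that, for some $c_*>0$, no bounded-error algorithm decides satisfiability of 3-CNF formulas with $m$ variables in time $O(2^{c_*m})$. All algorithms below may be randomized. We also use the standard fact that $\mathrm{NP}\subseteq\mathrm{BPP}$ implies $\mathrm{NP}=\mathrm{RP}$.

## 4 Approximate Bounded Synthesis

### 4.1 Demonstrations as Specifications

A *demonstration* is a pair $(w,b)\in\Sigma^+\times\{0,1\}$, and $\mathcal T$ *matches* it if $\mathcal T(w)=b$. A list of demonstrations may contain repetitions. It is *consistent* if no word occurs with both labels. Its *length* is the sum of the lengths of its words. Consistent lists are special cases of both kinds of specification from Section 3.

**Lemma 1.** *From a consistent list of $K$ demonstrations of length $n$, the following can be computed in polynomial time.*

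1. *A transition system with at most $n$ states that matches the whole list.*
2. *A safety automaton with at most $n+2$ states that is satisfied exactly by the systems that match the whole list.*
3. *Soft specifications $\mathsf G\varphi_1,\dots,\mathsf G\varphi_K$ of total size $O(n\log(|\Sigma|+1))$ over $\lceil\log(|\Sigma|+1)\rceil$ input propositions, where $\varphi_i$ uses no temporal operator other than $\mathsf X$, such that:*
   - *if a system with $k$ states matches the whole list, then a system with $k$ states has value $(K,K,K)$;*
   - *if $\mathcal T$ satisfies $\mathsf{FG}\varphi_i$ for $j$ indices $i$, then $\mathcal T$, restricted to $\Sigma$ and started in a suitable state, matches at least $j$ demonstrations.*

*Proof.* For (1), take the proper prefixes of the demonstrated words as states. On letter $a$ in state $w$, move to $wa$ if it is a state, and output $b$ if $(wa,b)$ is in the list. Define the remaining successors and outputs arbitrarily. For (2), use the same tree. Enter a rejecting sink on a wrong output, and otherwise enter a safe sink on leaving the tree.

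For (3), add a restart letter $\triangleright$ and encode the letters by valuations. For the $i$-th demonstration $(a_1\cdots a_\ell,b)$, let
$$\varphi_i=\neg\Big(\triangleright\wedge\mathsf X\big(a_1\wedge\mathsf X(a_2\wedge\cdots\wedge\mathsf X(a_\ell\wedge o\ne b)\cdots)\big)\Big).$$
A system that matches the list and returns to its initial state on $\triangleright$ satisfies every $\mathsf G\varphi_i$.

Conversely, given $\mathcal T$, choose a reachable state $s$ in a bottom strongly connected component, and let $s'$ be its successor on $\triangleright$. Suppose that $\mathcal T$ started in $s'$ does not match the $i$-th demonstration. The environment can move to $s$ and then forever repeat $\triangleright a_1\cdots a_\ell$ followed by a path back to $s$. The resulting trace violates $\mathsf{FG}\varphi_i$. ∎

### 4.2 Problem Formulation

Fix $\varepsilon\in(0,1/2)$. Our lower bounds concern the following promise problem.

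**Gap problem with bounds $(k,Z)$:** Given a consistent list of demonstrations, answer *yes* if some DFA with at most $k$ states matches all of them. Answer *no* if every implementation of size at most $Z$ matches at most a fraction $1/2+\varepsilon$ of them.

Implementations are transition systems unless another representation is named. Suppose an algorithm finds, on every yes-instance, an implementation of size at most $Z$ that matches a fraction above $1/2+\varepsilon$. Then it also solves the gap problem: we run it with a time limit and check its output against the list.

One of the two constant outputs matches half of any list. Together with Lemma 1(1), this shows that neither $1/2$ nor $n$ can be improved in a hardness result. For binary inputs there is a further upper bound.

**Proposition 1.** *Consider a realizable safety automaton with $n$ states and $\Sigma=\{0,1\}$, whose smallest implementation has $k$ states. A smallest implementation can be found in time $2^{O(k\log k)}\mathrm{poly}(n)$. An implementation with at most $(2k)^{2k}$ states can be found in time $\mathrm{poly}(n)$.*

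*Proof.* There are $(2j)^{2j}$ systems on $j$ given states with a given initial state. Each can be checked by a reachability test in its product with the automaton. Trying $j=1,2,\dots$ proves the first claim. For the second, try only those $j$ with $(2j)^{2j}\le n$. If no implementation is found, then $n<(2k)^{2k}$, and the implementation obtained by solving the game is small enough. ∎

## 5 Constraint Satisfaction as Bounded Synthesis

We now describe the reduction. We first associate linear functionals with a constraint system and bound their rank. We then construct the demonstrations and show that the rank controls the size of any system that predicts their labels.

### 5.1 Pseudo-Solutions and Their Rank

Fix a constraint system of arity $q$ and a degree $d\ge q$. We work with functions $\Gamma^N\to\mathbb F_2$, added and multiplied pointwise. Note that $f^2=f$ for each such function.

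For a partial assignment $\sigma$, let $[\sigma]$ be the indicator of the assignments that extend $\sigma$. Let $\mathcal F_j$ be the span of all $[\sigma]$ that assign at most $j$ variables. Then $\mathcal F_i\mathcal F_j\subseteq\mathcal F_{i+j}$.

A *monomial* is an indicator $[\sigma]$ in which no variable is assigned $0$. The empty monomial is the constant $1$. The functions $1$ and $[y=\alpha]$, for $\alpha\ne0$, form a basis of the functions of one variable. Hence the monomials in at most $j$ variables form a basis of $\mathcal F_j$. For $\Gamma=\{0,1\}$ they are the usual multilinear monomials.

Let $D=\dim\mathcal F_{2d}$, and let $B\ge D$ be the number of partial assignments to at most $2d$ variables. Let $\mathcal I\subseteq\mathcal F_{2d}$ be the span of those $[\sigma]$ that assign at most $2d$ variables and extend a forbidden assignment. Every function in $\mathcal I$ vanishes on every solution. Gaussian elimination computes a basis of $\mathcal I$ in time polynomial in $B$ and the size of the system.

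A *pseudo-solution* is a linear map $\lambda:\mathcal F_{2d}\to\mathbb F_2$ with $\lambda(1)=1$ and $\lambda(\mathcal I)=\{0\}$. Its *rank* is the rank of the bilinear form $(u,v)\mapsto\lambda(uv)$ on $\mathcal F_d$. Evaluation at a solution is a pseudo-solution of rank one.

Given $\lambda$, call $e\in\mathcal F_{d-q}$ *live* if $\lambda(eg)=1$ for some $g\in\mathcal F_q$.

**Lemma 2.** *If $e_1,\dots,e_t$ are live and $e_ie_j=0$ for $i\ne j$, then $\lambda$ has rank at least $t$.*

*Proof.* Choose $g_i\in\mathcal F_q$ with $\lambda(e_ig_i)=1$. The functions $e_ig_i$ and $e_j$ lie in $\mathcal F_d$, and the matrix with entries $\lambda(e_ig_i\cdot e_j)$ is the identity. ∎

The first rank bound uses constant degree and requires the system to be far from satisfiable.

**Lemma 3.** *Let $d=q+1$. If there is a pseudo-solution of rank at most $r$, then some assignment satisfies at least a fraction $r^{-q}$ of the constraints.*

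*Proof.* Let $\Gamma_i$ be the set of $\alpha$ for which $[y_i=\alpha]$ is live. By Lemma 2, $|\Gamma_i|\le r$. The set is nonempty, since $\sum_\alpha\lambda([y_i=\alpha])=\lambda(1)=1$.

Consider a constraint. The indicators of the assignments to its variables sum to $1$, so one of them has $\lambda([\sigma])=1$. This $\sigma$ is not forbidden, because $\lambda$ vanishes on $\mathcal I$. For each of its variables we have $[y_i=\sigma(y_i)]\cdot[\sigma]=[\sigma]$, and therefore $\sigma(y_i)\in\Gamma_i$. Choosing each $y_i$ independently and uniformly from $\Gamma_i$ thus satisfies the constraint with probability at least $r^{-q}$. The claim follows by averaging. ∎

The second bound applies to any unsatisfiable formula and grows exponentially with the degree.

**Lemma 4.** *Let the system be an unsatisfiable 3-CNF formula, and let $d=s+3$. Then every pseudo-solution has rank at least $(3/2)^s$.*

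*Proof.* Let $e\in\mathcal F_j$ be live, where $j<s$. Consider the subspace
$$A=\{h\in\mathcal F_1:\lambda(ehg)=0\text{ for all }g\in\mathcal F_3\}.$$
Thus $eh$ is live exactly when $h\notin A$. We claim that the subspace $A\cup(1+A)$ is not all of $\mathcal F_1$.

Suppose it is. Then for each $i$ there is $z_i\in\{0,1\}$ with $y_i+z_i\in A$. Replacing the variables of each monomial by these values, one at a time, writes any $g\in\mathcal F_3$ as
$$g=g(z)+\sum_i(y_i+z_i)g_i,\qquad g_i\in\mathcal F_2.$$
Hence $\lambda(eg)=g(z)\lambda(e)$ for all $g\in\mathcal F_3$. Since $e$ is live, $\lambda(e)=1$. The assignment $z$ violates some clause. Let $g$ be the indicator of the assignment forbidden by that clause. Then $\lambda(eg)=1$, although $eg\in\mathcal I$. This contradiction proves the claim.

A uniformly random $h\in\mathcal F_1$ therefore lies outside $A\cup(1+A)$ with probability at least $1/2$. In that case both $eh$ and $e(1+h)$ are live. In every case at least one of them is live, because their sum is $e$.

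Start with the family $\{1\}$. Given a family of live functions in $\mathcal F_j$ with pairwise products zero, replace each member $e$ by the live functions among $eh$ and $e(1+h)$, using the same $h$ for all members. The new functions lie in $\mathcal F_{j+1}$ and again have pairwise products zero. By linearity of expectation, some $h$ increases the size of the family by a factor of at least $3/2$. After $s$ steps, apply Lemma 2. ∎

### 5.2 Encoding of Constraint Systems as Demonstrations

If $1\in\mathcal I$, the system has no solution, and the reduction can answer directly. We assume from now on that $1\notin\mathcal I$.

Fix $L\ge1$. For a tuple $x=(u_1,v_1,\dots,u_L,v_L,p)\in\mathcal F_d^{2L}\times\mathcal F_{2d}$, define
$$P(x)=p+\sum_{j=1}^Lu_jv_j .$$
For $b\in\{0,1\}$, let $\mathcal D_b$ be the uniform distribution on the tuples with $P(x)\in b+\mathcal I$. To sample from it, choose all $u_j$, all $v_j$, and an element $\iota\in\mathcal I$ uniformly, and set $p=b+\iota+\sum_ju_jv_j$.

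A *random demonstration* is obtained by choosing $b$ uniformly, drawing $x$ from $\mathcal D_b$, and writing $x$ as a word with label $b$. We use two ways of writing $x$. In both, the monomials of a function are listed in a fixed order.

**Monomial encoding:** The letters are $\#$ and the pairs $(U,\mu)$, $(V,\mu)$, $(W,\mu)$, where $\mu$ is a monomial in at most $2d$ variables. Thus $|\Sigma|=3D+1$. The components of $x$ are written in order:

- $u_j$ as the letters $(U,\mu)$ for its monomials $\mu$;
- $v_j$ as the letters $(V,\mu)$ for its monomials, followed by $\#$;
- $p$ as the letters $(W,\mu)$ for its monomials, followed by $\#$.

**Binary encoding:** This encoding applies when the system is a 3-CNF formula with $m\ge 16$ variables. Replace each letter $(R,y_{i_1}\cdots y_{i_t})$, where $R\in\{U,V,W\}$, by the instructions $\mathsf{mul}_{i_1}\cdots\mathsf{mul}_{i_t}R$. Write $U,V,W,\#$ as $000,001,010,011$. Divide the variables into blocks of $\ell=\lfloor\frac12\log m\rfloor$ consecutive variables, and give the blocks binary addresses of length $\lceil\log\lceil m/\ell\rceil\rceil$. Write $\mathsf{mul}_i$ as $1$, followed by the address of the block containing $y_i$, followed by $0^j1$. Here $j\in\{0,\dots,\ell-1\}$ is the position of $y_i$ in its block.

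In both encodings the word determines $x$. The cosets $\mathcal I$ and $1+\mathcal I$ are disjoint, so every list of random demonstrations is consistent. A random demonstration is generated in time polynomial in $B$, $L$, and the size of the system.

**Example 1.** Suppose that a constraint over $\{0,1\}$ forbids $y_1=y_2=1$, so that $y_1y_2\in\mathcal I$. Let $L=1$, $u_1=y_1$, $v_1=y_2+y_3$ and $p=1+y_1y_3$. Then $P(x)=1+y_1y_2$, and the word
$$(U,y_1)(V,y_2)(V,y_3)\,\#\,(W,1)(W,y_1y_3)\,\#$$
has label $1$. This label is the value of $P(x)$ at every solution.

**Lemma 5.** *Suppose that the system has a solution $z$. In the monomial encoding, a DFA with four states matches every random demonstration. In the binary encoding, a DFA with $O(m/\log m)$ states does so.*

*Proof.* For the monomial encoding, the states are the pairs $(\alpha,\gamma)\in\mathbb F_2^2$, and the initial state is $(0,0)$. The letters act as follows:

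| Letter | Effect |
|---|---|
| $(U,\mu)$ | $\alpha\leftarrow\alpha+\mu(z)$ |
| $(V,\mu)$ | $\gamma\leftarrow\gamma+\alpha\,\mu(z)$ |
| $(W,\mu)$ | $\gamma\leftarrow\gamma+\mu(z)$ |
| $\#$ | $\alpha\leftarrow0$ |

A state is accepting if $\gamma=1$. Reading $u_j$ and $v_j$ adds $u_j(z)v_j(z)$ to $\gamma$ and leaves $\alpha=0$. The final value of $\gamma$ is therefore $P(x)(z)$. This equals $b$, because $\mathcal I$ vanishes at $z$.

For the binary encoding, add a bit $\pi$, initially $1$. The instruction $\mathsf{mul}_i$ multiplies $\pi$ by $z_i$. Each of $U,V,W$ acts as in the table with $\pi$ in place of $\mu(z)$, and then resets $\pi$ to $1$.

It remains to decode the instructions. Besides $(\alpha,\gamma,\pi)$, the DFA stores a control state. This is a proper prefix of a three-bit code, a proper prefix of an address, or a nonempty bit string of length at most $\ell$. On the last bit of an address, the DFA moves to the string of values that $z$ gives to the addressed block. Each following $0$ deletes the first bit of this string. The final $1$ multiplies $\pi$ by the first remaining bit and ends the instruction. Transitions that no encoded word uses are arbitrary. There are at most $4+2\lceil m/\ell\rceil+2^{\ell+1}=O(m/\log m)$ control states. ∎

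### 5.3 Lower Bound on the Implementation Size

The next lemma is the core of the reduction. It holds for both encodings.

**Lemma 6.** *Suppose that every pseudo-solution has rank at least $r$. Then every transition system with at most $2^{r-2}$ states matches a random demonstration with probability at most $1/2+2^{D-L}$.*

*Proof.* Let $\mathcal T=(S,s_0,\tau)$ be such a system, and write $\mathcal T(x)$ for its last output on the word of $x$. Expectations without a named distribution are uniform.

*Reduction to one pseudo-solution.* For uniform $x$, the function $P(x)$ is uniform in $\mathcal F_{2d}$, because $p$ is. By orthogonality of characters, the density of $\mathcal D_b$ with respect to the uniform distribution is
$$|\mathcal F_{2d}/\mathcal I|\cdot\mathbf 1\{P(x)+b\in\mathcal I\}=\sum_{\lambda}(-1)^{\lambda(P(x))+b\lambda(1)},$$
where $\lambda$ ranges over the linear functionals that vanish on $\mathcal I$. When we subtract the two densities, the terms with $\lambda(1)=0$ cancel. Thus
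$$\mathbb E_{\mathcal D_0}\mathcal T(x)-\mathbb E_{\mathcal D_1}\mathcal T(x)=2\sum_{\lambda\text{ pseudo-solution}}\mathbb E_x\big[\mathcal T(x)(-1)^{\lambda(P(x))}\big].\tag{1}$$
We show that each expectation on the right has absolute value at most $2^{-L}$.

*One pair $(u,v)$.* Fix a pseudo-solution $\lambda$. Let $\delta_U(s,u)$ be the state reached from $s$ by reading the encoding of $u$ as one of the $u_j$. Define $\delta_V(s,v)$ in the same way. For $f:S\to\mathbb R$, put
$$(\Phi f)(s)=\mathbb E_{u,v}\Big[(-1)^{\lambda(uv)}f\big(\delta_V(\delta_U(s,u),v)\big)\Big].$$
We claim that $\|\Phi f\|_\infty\le\frac12\|f\|_\infty$. By scaling, assume $\|f\|_\infty\le1$. For $t\in S$, let
$$G_t(u)=\mathbb E_v\big[(-1)^{\lambda(uv)}f(\delta_V(t,v))\big].$$
Expanding the square gives
$$\mathbb E_u\,G_t(u)^2=\mathbb E_{v,v'}\Big[f(\delta_V(t,v))\,f(\delta_V(t,v'))\;\mathbb E_u(-1)^{\lambda(u(v+v'))}\Big].$$
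The inner expectation is $1$ if $v+v'$ lies in the kernel of the bilinear form, and $0$ otherwise. The first event has probability at most $2^{-r}$, so $\mathbb E_uG_t(u)^2\le2^{-r}$. Since $(\Phi f)(s)=\mathbb E_u\,G_{\delta_U(s,u)}(u)$, the Cauchy–Schwarz inequality yields
$$(\Phi f)(s)^2\le\mathbb E_u\,G_{\delta_U(s,u)}(u)^2\le\sum_{t\in S}\mathbb E_u\,G_t(u)^2\le|S|\,2^{-r}\le\tfrac14 .$$
This proves the claim.

*All pairs.* Let $\mathrm{out}(s,p)$ be the last output when the encoding of $p$ is read from $s$. Let $f_0(s)=\mathbb E_p[(-1)^{\lambda(p)}\mathrm{out}(s,p)]$, so that $\|f_0\|_\infty\le1$. The components of a uniform $x$ are independent, and
$$(-1)^{\lambda(P(x))}=(-1)^{\lambda(p)}\prod_{j=1}^L(-1)^{\lambda(u_jv_j)}.$$
Therefore
$$\big|\mathbb E_x[\mathcal T(x)(-1)^{\lambda(P(x))}]\big|=\big|(\Phi^Lf_0)(s_0)\big|\le2^{-L}.$$

There are at most $2^{D-1}$ pseudo-solutions, so (1) has absolute value at most $2^{D-L}$. The probability of a match is $\frac12+\frac12(\mathbb E_{\mathcal D_1}\mathcal T(x)-\mathbb E_{\mathcal D_0}\mathcal T(x))$, which gives the lemma. ∎

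Sampling transfers this bound to a finite list.

**Lemma 7.** *Suppose that every pseudo-solution has rank at least $r$, and that $2^{D-L}\le\varepsilon/2$. Let $\mathcal H$ be a set of at most $2^h$ functions, each computed by a transition system with at most $2^{r-2}$ states. Draw $K=\lceil4(h+2)/\varepsilon^2\rceil$ independent random demonstrations. With probability at least $9/10$, no member of $\mathcal H$ matches more than a fraction $1/2+\varepsilon$ of them.*

*Proof.* By Lemma 6 and Hoeffding's inequality, a fixed member exceeds this fraction with probability at most $e^{-\varepsilon^2K/2}\le e^{-2h-4}$. The union bound gives a total of at most $e^{-4}<1/10$. ∎

### 5.4 Hardness of Approximation

We now combine the encoding with each of the two rank bounds. By majority voting, we may assume that an algorithm for the gap problem errs with probability at most $1/10$. Formulas below any fixed size are decided directly.

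**Theorem 1.** *Let $\varepsilon\in(0,1/2)$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm distinguishes the following cases for a consistent list of demonstrations of length $n$:*

- *some DFA with four states matches all demonstrations;*
- *every transition system with at most $n^{1-\varepsilon}$ states matches at most a fraction $1/2+\varepsilon$ of them.*

*Proof.* Given a 3-CNF formula of length $m$, construct the system of Fact 1. Set $d=q+1$ and $L=D+m$, and use the monomial encoding. Since $d$ is constant, $B$ is polynomial in $m$. Hence there is a constant $c$ such that $|\Sigma|$ and the length of each word are at most $m^c$.

Let $A=\lceil(2c+1)/\varepsilon\rceil$ and $Z=m^A$. Let $\mathcal H$ consist of the functions computed by transition systems with at most $Z$ states. Then $|\mathcal H|\le2^h$ for $h=\lceil Z|\Sigma|\log(2Z)\rceil$. Draw $K$ demonstrations as in Lemma 7. This takes polynomial time. For large $m$, the length of the list satisfies
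$$n\le Km^c\le m^{A+2c+1},$$
and so $n^{1-\varepsilon}\le Z$.

If the formula is satisfiable, the first case holds by Lemma 5. Suppose that it is not, and let $r=\lceil\log^2m\rceil$. For large $m$ we have $r^{-q}>2^{-(\log m)^{1/3}}$, so by Lemma 3 every pseudo-solution has rank greater than $r$. We also have $Z\le2^{r-2}$ and $2^{D-L}=2^{-m}\le\varepsilon/2$. By Lemma 7, the second case holds with probability at least $9/10$.

An algorithm that distinguishes the cases would thus decide satisfiability in polynomial time with error at most $1/5$. This implies $\mathrm{NP}=\mathrm{RP}$. ∎

**Theorem 2.** *Assume rETH. Fix a one-pass representation, $\varepsilon\in(0,1/2)$, and $c\ge1$. There is $\delta>0$ such that no algorithm, given $k$ and a consistent list of binary demonstrations of length $n$, distinguishes the following cases in time $O(2^{\delta k\log k}n^c)$:*

- *some DFA with at most $k$ states matches all demonstrations;*
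- *every implementation of size at most $2^{\delta k\log k}$ in the given representation matches at most a fraction $1/2+\varepsilon$ of them.*

*Proof.* Consider a 3-CNF formula with $m$ variables. Let $k=\Theta(m/\log m)$ be the bound from Lemma 5, so that $k\log k\le c_1m$ for an absolute constant $c_1$. Let $a$ be the constant of the representation. For a constant $\theta\in(0,1/6)$ to be chosen below, put
$$\delta=\frac{\theta}{2ac_1},\qquad s=\lceil\theta m\rceil,\qquad d=s+3,\qquad L=D+m,\qquad Z=2^{\delta k\log k}.$$
Let $\mathcal H$ consist of the functions with a representation of size at most $Z$. Since $Z^a\le2^{\theta m/2}$, we have $|\mathcal H|\le2^h$ for $h=\lceil2^{\theta m/2}\rceil$. Moreover, each member of $\mathcal H$ is computed by a transition system with at most $2^h$ states. Draw $K$ demonstrations as in Lemma 7, using the binary encoding.

If the formula is satisfiable, the first case holds by Lemma 5. Otherwise, Lemma 4 shows that every pseudo-solution has rank at least $r=(3/2)^s$. Since $\log(3/2)>1/2$, we have $h\le r-2$ for large $m$. By Lemma 7, the second case holds with probability at least $9/10$.

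It remains to bound the running time. For large $m$ we have $2d\le3\theta m$. Writing $H$ for the binary entropy function, we obtain
$$B\le2^{2d}\sum_{j\le2d}\binom mj\le2^{\kappa m},\qquad\text{where }\kappa=3\theta+H(3\theta).$$
Also $K=O(2^{\theta m/2})$. The list therefore has length $2^{O(\kappa m)}$ and is generated in time $2^{O(\kappa m)}$, with absolute constants in the exponents. An algorithm as in the statement would decide satisfiability with error at most $1/5$ in time $2^{O(c\kappa m)}$. Since $\kappa$ tends to $0$ with $\theta$, a sufficiently small $\theta$ contradicts rETH. ∎

By Proposition 1, both occurrences of $k\log k$ in Theorem 2 are optimal for transition systems, up to the constant factor.

### 5.5 Consequences for Synthesis and Learning

The theorems apply directly to the minimum consistent DFA problem, since every DFA is a transition system of the same size. Lemma 1 transfers them to synthesis.

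**Corollary 1.** *Let $\varepsilon\in(0,1/2)$. Unless $\mathrm{NP}=\mathrm{RP}$, neither of the following tasks can be solved in polynomial time.*

1. *Given a safety automaton with $n$ states that has a four-state implementation, find an implementation with at most $n^{1-\varepsilon}$ states.*
2. *Given $K$ syntactically safe soft specifications $\mathsf G\varphi_i$ of total size $n$, for which a four-state system has value $(K,K,K)$, find a system with at most $n^{1-\varepsilon}$ states that satisfies $\mathsf{FG}\varphi_i$ for more than $(1/2+\varepsilon)K$ indices.*

*Under rETH, replace four by a given bound $k$, and $n^{1-\varepsilon}$ by $2^{o(k\log k)}$. Then neither task can be solved in time $2^{o(k\log k)}\mathrm{poly}(n)$, even with two input propositions and one output proposition.*

*Proof.* Discard unused letters and apply Lemma 1(2) or (3) to the given list. The size grows by at most a logarithmic factor, which is absorbed by using Theorem 1 with $\varepsilon/2$. Check the returned system against the list, trying each of its states as the initial state. By Lemma 1, this solves the gap problem. The last claim follows in the same way from Theorem 2. ∎

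The soft specifications in these instances are jointly realizable, and Lemma 1 constructs an implementation in polynomial time. What is hard is to make use of the existence of a small one.

**Corollary 2.** *Consider PAC learning algorithms that output an explicit DFA with error at most $1/2-\varepsilon$, for a fixed $\varepsilon>0$. Unless $\mathrm{NP}=\mathrm{RP}$, no such algorithm learns four-state DFAs in time polynomial in the alphabet size and the example length. Under rETH, no such algorithm learns binary $k$-state DFAs in time $2^{o(k\log k)}$ times a polynomial in the example length.*

*Proof.* Use the random demonstrations from the proofs of Theorems 1 and 2, respectively, as examples. Run the learner with a time limit, and estimate its accuracy on fresh examples. If the formula is satisfiable, Lemma 5 provides a target DFA, so the learner reaches accuracy $1/2+\varepsilon$. Otherwise, its output has no more states than its running time, which is below $2^{r-2}$ for large $m$. By Lemma 6, the accuracy is then at most $1/2+2^{-m}$. This decides satisfiability in polynomial time in the first case, and in time $2^{O(\kappa m)}$ in the second. ∎

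These results do not give hardness of learning by arbitrary polynomial-size circuits. Gaussian elimination finds a pseudo-solution $\lambda$, and a circuit of size polynomial in $B$ computes the label $\lambda(P(x))$. The circuits excluded by Theorem 2 are exponentially larger than the optimum, but they are smaller than the length of a demonstration.

## 6 Conclusion and Future Work

We determined how well the smallest implementation of an explicit safety specification can be approximated. With a growing alphabet, four states cannot be distinguished efficiently from almost $n$ states. With a fixed alphabet, the better of enumeration and game solving is optimal up to the constant in the exponent. Both conclusions persist when the implementation only has to do slightly better than chance on a list of demonstrations. Thus the exponential search in bounded synthesis and bounded maximum realizability is unavoidable in the worst case, under the stated assumptions.

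Our reductions are randomized, and we do not know whether Theorem 1 follows from $\mathrm P\ne\mathrm{NP}$ alone. We also leave open whether it holds with two or three states in place of four, and whether its bound $n^{1-\varepsilon}$ extends to nondeterministic automata. On the algorithmic side, it would be useful to identify structural conditions on specifications under which small implementations can be found efficiently.
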